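# Complete heat trace expansions for Fuchs type operators on stratified spaces of any depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lesch determined the heat trace of a positive elliptic operator of Fuchs type, on a manifold with isolated conical singularities, up to $O(\log t)$. We prove a complete expansion for operators of any order on compact stratified spaces of any depth, for the Friedrichs extension under a Hardy inequality. We prove the same expansion for the absolute and relative Hodge Laplacians of every wedge metric, with no Witt or spectral gap condition. In Lesch's original setting no Hardy inequality is needed, and we obtain the expansion he predicted for the Friedrichs extension, in every order and weight. The proof uses no singular parametrix. It rests on a differential identity for the heat trace under dilations.

## 1. Introduction

### 1.1 Lesch's theorem

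Let $M$ be the interior of a compact $n$-manifold with boundary $N$, and let $E$ be a Hermitian bundle. Assume the metrics are products on a collar $[0,1)_x\times N$. An operator of *Fuchs type*, of order $\mu\ge1$ and weight $\nu>0$, has on the collar the form
$$L_0=x^{-\nu}\sum_{i=0}^{\mu}A_i(x)(-x\partial_x)^i,\qquad A_i\in C^\infty\big([0,1),\mathrm{Diff}^{\mu-i}(N;E)\big).\tag{1}$$
It is *elliptic* if it is elliptic on $M$ and $\sum A_i(0)z^i$ is elliptic with parameter $z\in i\mathbb R$.

Write $a_j=a_j(L)$ for the local heat densities, so that on $M$
$$\operatorname{tr}e^{-tL}(p,p)\,d\mathrm{vol}\sim\sum_j a_j\,t^{(j-n)/\mu}.$$
Lesch [Le, Introduction and §2.4] proved that every positive self-adjoint extension $L$ of an elliptic $L_0$ satisfies
$$\operatorname{Tr}e^{-tL}=\sum_{j<n}t^{(j-n)/\mu}\int_M a_j+O(\log t).\tag{2}$$
He asked when his method gives a complete expansion in the terms $t^{(j-n)/\mu}$, $t^{(j-n)/\mu}\log t$ and $t^{i/\nu}$.

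### 1.2 The best previous results

**Isolated cones, any order, $\nu=\mu$.** Gil [Gi] and Loya [Lo] obtained complete expansions for the minimal domain. Gil, Krainer and Mendoza [GKM1] treated stationary domains, including the Friedrichs extension. Their expansion allows higher powers of $\log t$. Under ray conditions they also treated all other domains [GKM2], where exotic terms occur; see also [KLP].

**One edge.** Brüning and Seeley [BS3] treated Friedrichs extensions of second order operators; see also [MV]. For arbitrary order, [GKM3] expands the resolvent trace of the *minimal* extension, under conditions ensuring that this resolvent exists. For a symmetric operator with a self-adjoint extension, this forces essential self-adjointness.

**Arbitrary depth.** The results I know of concern Laplacians.

- Cheeger [Ch] treated piecewise flat spaces.
- Hartmann, Lesch and Vertman [HLV] treated the Hodge Laplacian under a spectral Witt condition: the tangential operators have no spectrum in $[-2,2]$.
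- Albin and Gell-Redman [AG] treated squares of possibly perturbed Dirac type operators. They assume a totally geodesic wedge metric and invertible boundary families, which is their Witt assumption.
- Without a Witt condition, Álvarez López and Calaza [AC] proved that the absolute and relative Hodge Laplacians have discrete spectrum, with a polynomial lower bound on the eigenvalues.

### 1.3 Stratified spaces

Let $X$ be a compact smoothly stratified space of dimension $n$, with dense regular part $M$. Strata of codimension one are allowed. We use the following standard facts; see [ALMP, §2] and [AG, §1].

The space $X$ has a resolution $\tilde X$, a compact manifold with corners with interior $M$ and fibred boundary hypersurfaces. Let $\rho$ be the product of their defining functions. The vector fields tangent to the fibres form a Lie algebra $\mathcal V_e$, which generates the algebra $\mathrm{Diff}_e$. The fields $\rho^{-1}\mathcal V_e$ are the sections of a vector bundle over $\tilde X$. A *wedge metric* is any smooth positive definite metric on this bundle.

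A point of a singular stratum $Y$ of dimension $b$ has a *chart* $B^b\times\mathrm{Cone}(Z)$, where the link $Z$ is compact and smoothly stratified. The chart lifts to $B^b_y\times[0,R)_r\times\tilde Z$. There:

- $\rho$ is a smooth positive multiple of $r\rho_Z$;
- $\mathcal V_e$ is generated by $r\rho_Z\partial_y$, $r\rho_Z\partial_r$ and $\mathcal V_e(Z)$;
- $dy^2+dr^2+r^2g_Z$ is a wedge metric if $g_Z$ is one.

Write $Y<Y'$ if $Y\subset\overline{Y'}\setminus Y'$. The points of the chart with $r>0$ lie in strata $Y'>Y$.

Let $\ell(j)$ be the largest $l$ for which there is a chain $Y_1<\dots<Y_l$ of singular strata, all of codimension at most $j$. Thus $\ell(j)\le\operatorname{depth}X$. Let $j_0$ be the least codimension of a singular stratum, so that $\ell(j)=0$ for $j<j_0$.

### 1.4 New results

The operators in $\rho^{-\mu}\mathrm{Diff}^\mu_e$ are the iterated version of (1) with $\nu=\mu$. Such an operator $L_0$ is *elliptic* if the edge principal symbol of $\rho^\mu L_0$ is invertible over all of $\tilde X$.

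**Theorem 1.** *Fix a wedge metric and a Hermitian bundle $E\to\tilde X$. Let $L_0\in\rho^{-\mu}\mathrm{Diff}_e^\mu(\tilde X;E)$ be symmetric and elliptic of order $\mu\geq1$. Suppose that for some $c>0$ and $C$,*
$$(L_0u,u)\ge c\|\rho^{-\mu/2}u\|^2-C\|u\|^2,\qquad u\in C_c^\infty(M;E).\tag{H}$$
*Let $L$ be the Friedrichs extension. Then for every $\varphi\in C^\infty(\tilde X)$, as $t\to0$,*
$$\operatorname{Tr}(\varphi e^{-tL})\sim\sum_{j=0}^\infty\sum_{l=0}^{\ell(j)}c_{jl}\,t^{(j-n)/\mu}\log^lt.\tag{3}$$
*For $j<j_0$ one has $c_{j0}=\int_M\varphi a_j$, and this integral converges absolutely.*

Indicial roots may vary and cross along the strata, and $L_0$ need not be essentially self-adjoint. Every semibounded elliptic $L_0$ satisfies (H) after adding $\delta\rho^{-\mu}$, for any $\delta>0$. So (H) excludes only borderline operators. The next two theorems do not assume it.

**Theorem 2.** *Fix any wedge metric on $X$ and any flat bundle over $\tilde X$ with a smooth Hermitian metric. Let $d$ be the minimal or the maximal closed extension of the exterior derivative. Then the conclusion of Theorem 1 holds, with $\mu=2$, for $L=d^*d+dd^*$ in each form degree.*

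The standard Tauberian and Mellin transform arguments give two consequences in both theorems. Weyl's law holds. The zeta function extends meromorphically to $\mathbb C$, with poles only at the points $(n-j)/\mu$, of order at most $\ell(j)+1$.

Theorem 2 covers non-Witt spaces. It also covers the Dirichlet and Neumann Laplacians on compact Riemannian manifolds with corners, whose metrics lift to wedge metrics when the corners are blown up.

In Lesch's setting, put $\gamma_j=\nu(j-n)/\mu$, and write on the collar
$$\int_N a_j=x^{-\gamma_j-1}\alpha_j(x)\,dx .$$
The function $\alpha_j$ is smooth up to $x=0$ (see §8). We write f.p. for the Hadamard finite part of an integral.

**Theorem 3.** *Let $L_0$ as in (1) be elliptic, symmetric and bounded below, with any $\nu>0$. Then there are constants $\beta_i$ such that its Friedrichs extension $L_F$ satisfies*
$$\operatorname{Tr}e^{-tL_F}\sim\sum_{j\ge0}\Big(\mathrm{f.p.}\!\int_Ma_j\Big)t^{\frac{j-n}{\mu}}+\sum_{i\ge0}\beta_i\,t^{\frac i\nu}-\frac1\nu\sum_{j:\ \gamma_j\in\mathbb N_0}\frac{\alpha_j^{(\gamma_j)}(0)}{\gamma_j!}\,t^{\frac{j-n}{\mu}}\log t .$$
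*Every self-adjoint extension $L$ satisfies*
$$\operatorname{Tr}e^{-tL}=\sum_{j<n}t^{(j-n)/\mu}\int_Ma_j-\frac{\alpha_n(0)}{\nu}\log t+O(1).\tag{4}$$

**What is new.**

- Theorem 1 treats arbitrary order and arbitrary depth together. Already for one edge it includes higher order operators that are not essentially self-adjoint.
- For the Hodge Laplacian, Theorem 2 removes the Witt conditions of [HLV, AG] and their restrictions on the wedge metric.
- Theorem 3 contains (2). Compared with [GKM1], it allows every weight, shows that only the first power of $\log t$ occurs, and computes all logarithmic coefficients. Formula (4) is in [GKM1] for $\nu=\mu$ under ray conditions. For earlier second order cases see [Le, §2.4].

We do not treat group actions, non-self-adjoint operators, or the other domains covered in [GKM2, AG].

**Method.** The use of scaling goes back to Cheeger [Ch], and Lemma 7 below is a form of the singular asymptotics lemma of Brüning and Seeley [BS1]. The new step is to place all dilates of $L$, including the limiting one, in a single smooth family of operators *on the same compact space*. Differentiating along this family lowers the depth of the problem by one.

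## 2. Regular families

In Lesch's setting, let $\tilde X$ be the manifold with boundary and let $X=\tilde X/N$. A *cutoff* is then a smooth real function that is constant near $N$.

In the stratified setting, a cutoff is a real $\chi\in C^\infty(\tilde X)$ that descends to $X$. Such a function satisfies $\mathcal V_e\chi\subset\rho C^\infty(\tilde X)$.

In both settings cutoffs provide partitions of unity on $X$. Supports are always taken in $X$.

Let $S$ be a compact cube of parameters, and let $\mu=2k$. We consider self-adjoint realisations $L_s$, $s\in S$, of differential operators of order $2k$ on $M$ with positive definite principal symbol. The inner product may depend on $s$: it is $(u,v)_s=(B_su,v)$, where $B_s$ is a uniformly bounded and uniformly positive bundle map. The coefficients and $B_s$ are smooth on $S\times M$.

We call the family **regular** if it has the following two properties.

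**(R1)** For some $z_0$ we have $L_s+z_0\ge1$. The map $s\mapsto(L_s+z_0)^{-1}$ is $C^\infty$ in operator norm and bounded in some Schatten class $\mathcal S_p$, $p<\infty$.

**(R2)** Let $q_s$ be the closed form of $L_s+z_0$, with domain $V_s$, and put $\|u\|_\lambda^2=q_s(u,u)+\lambda\|u\|_s^2$. Then $H^k_{\rm comp}(M)\subset V_s\subset H^k_{\rm loc}(M)$, and $q_s(u,v)=0$ when $u,v$ have disjoint supports. Cutoffs $\chi$ preserve $V_s$. For some $\theta>0$ and all $\lambda\ge1$,
$$\|\chi u\|_\lambda\le C\|u\|_\lambda,\qquad|q_s(\chi u,v)-q_s(u,\chi v)|\le C\lambda^{-\theta}\|u\|_\lambda\|v\|_\lambda .$$
The constant $C$ is uniform in $s$ and on compact smooth families of cutoffs.

By the min–max principle, the Schatten bound in (R1) follows from this criterion:

**(W)** There are $C,m$ such that for all $s$ and $0<\delta<1$, the inequality $\|u\|\le C\delta\|u\|_{V_s}$ holds on a subspace of $V_s$ of codimension at most $C\delta^{-m}$.

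Call a smooth function $F(s,t)$ *tempered* if each derivative in $(s,t)$ is $O(t^{-K})$ as $t\to0$, for some $K$ and uniformly in $s$. Write $F\equiv G$ if $F-G$ and all its parameter derivatives are $O(t^\infty)$. Call an asymptotic expansion *smooth* if its coefficients are smooth in the parameters and it holds uniformly after any number of parameter derivatives.

The interpolation inequality on a cube,
$$\|f\|_{C^m}\le C\|f\|_{C^0}^{1/2}\|f\|_{C^{2m}}^{1/2},$$
applied to remainders, gives:

**(I)** A tempered function that is uniformly $O(t^\infty)$ is $\equiv0$. A uniform power–logarithm expansion of a tempered function is smooth if its coefficients are smooth.

**Lemma 4.** *If $(L_s)$ is regular and $\varphi_s$ is smooth on $S\times\tilde X$, then $\operatorname{Tr}(\varphi_se^{-tL_s})$ is tempered.*

*Proof.* We may assume $z_0=0$. Let $\Sigma=\{|\arg z|\le3\pi/4\}$ and $R_s(z)=(L_s+z)^{-1}$. Then
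$$R_s(z)=R_s(0)\big(1+zR_s(0)\big)^{-1},$$
and the last factor is uniformly bounded on $\Sigma$. Hence $R_s(z)$ is uniformly bounded in $\mathcal S_p$, and its $s$-derivatives grow at most polynomially in $z$ in operator norm.

By the Leibniz rule, each term of $\partial_s^\alpha(R_s(z)^m)$ has at least $m-|\alpha|$ undifferentiated factors. For $m\ge|\alpha|+p$, its trace norm therefore grows at most polynomially. Now use
$$e^{-tL_s}=\frac{(m-1)!}{2\pi i\,t^{m-1}}\int_{\partial\Sigma}e^{tz}R_s(z)^m\,dz .$$
Every operator norm derivative of $e^{-tL_s}$ in $(s,t)$ thus has trace norm $O(t^{-K})$ for some $K$. By Taylor's formula these are also derivatives in trace norm. ∎

Let $\Phi:O'\to O$ identify open subsets of two of our spaces, together with their resolutions and cutoffs. We say that *$L'$ on $O'$ is isomorphic via $\Phi$ to $L$* if there is a unitary $U:L^2(O)\to L^2(O')$ with these properties:

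- $U$ is pull-back by $\Phi$, followed by a smooth bundle isomorphism;
- $U$ identifies the elements of the two form domains that have compact support in $O$ and $O'$, and it identifies the forms on them.

**Lemma 5 (locality).** *Suppose in addition that $L$ and $L'$ satisfy (R1) and (R2). If $\varphi$ is bounded and supported in a compact set $K\subset O$, then*
$$\operatorname{Tr}(\varphi e^{-tL})-\operatorname{Tr}\big((\varphi\circ\Phi)e^{-tL'}\big)=O(t^\infty).$$
*The estimate is uniform when $L,L'$ vary in regular families, $\Phi$ in a compact smooth family, and $\varphi$ in a bounded set.*

*Proof.* Identify the two sides by $U$, and add a common constant so that $L,L'\ge1$. Choose cutoffs $\chi_0,\dots,\chi_m$ supported in $O$, with $\chi_0=1$ near $K$ and $\chi_{i+1}=1$ near $\operatorname{supp}\chi_i$.

Let $f\in L^2$ be supported in $K$, and let $z\in\Sigma$ with $\lambda=|z|\ge1$. Put
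$$u=(L+z)^{-1}f,\qquad u'=(L'+z)^{-1}f,\qquad w_i=\chi_i(u-u').$$
The form $q_z=q+z(\cdot,\cdot)$ satisfies $|q_z(v,v)|\ge c\|v\|_\lambda^2$. Hence $\|w_m\|_\lambda\le C\|f\|$.

Both $u$ and $u'$ solve the same equation on $O$, so $q_z(w_{i+1},\chi_iw_i)=0$. Also $w_i=\chi_iw_{i+1}$. Therefore
$$c\|w_i\|_\lambda^2\le\big|q(\chi_iw_{i+1},w_i)-q(w_{i+1},\chi_iw_i)\big|\le C\lambda^{-\theta}\|w_{i+1}\|_\lambda\|w_i\|_\lambda .$$
It follows that $\|w_0\|\le C|z|^{-m\theta}\|f\|$, and $m$ is arbitrary.

Integrate against $e^{tz}$ over $t^{-1}+\partial\Sigma$. This shows that $T=1_K(e^{-tL}-e^{-tL'})1_K$ has operator norm $O(t^\infty)$. By (R1),
$$\operatorname{Tr}|T|^{1/2}\le C\big(\operatorname{Tr}e^{-tL/2}+\operatorname{Tr}e^{-tL'/2}\big)=O(t^{-p}).$$
Thus $\operatorname{Tr}|T|\le\|T\|^{1/2}\operatorname{Tr}|T|^{1/2}=O(t^\infty)$. ∎

**Lemma 6.** *If $(L_s)$ is regular and $\varphi_s$ is smooth and supported in a compact subset of $M$, there is a smooth expansion*
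$$\operatorname{Tr}(\varphi_se^{-tL_s})\sim\sum_jt^{(j-n)/\mu}\int\varphi_s\,a_j(L_s).$$

*Proof.* By a partition of unity, we may work in a coordinate ball. Trivialise the bundle so that $(\cdot,\cdot)_s$ becomes the standard inner product, and embed the ball in a flat torus.

Choose smooth $\vartheta_1,\vartheta_2$ with $\vartheta_1^2+\vartheta_2^2=1$, where $\vartheta_1$ is supported in the ball and equals $1$ near the support of $\varphi_s$. Then $\vartheta_1L_s\vartheta_1+\vartheta_2\Delta^k\vartheta_2$ is a smooth family of symmetric operators on the torus with positive principal symbol. Its classical heat expansion [Gk] is uniform in $s$. Now apply Lemma 5, Lemma 4 and (I). ∎

## 3. A singular asymptotics lemma

**Lemma 7.** *Let $b\in\mathbb N_0$. Let $f(s,\varepsilon,h)$ be smooth on $S\times[0,1]\times(0,1]$. Suppose it has an expansion as $h\to0$, smooth in $(s,\varepsilon)$,*
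$$f\sim\sum_\gamma\sum_{l\le l_\gamma}f_{\gamma l}(s,\varepsilon)\,h^\gamma\log^lh,$$
*where $\gamma$ runs through a real sequence tending to $+\infty$. Then*
$$I(s,h)=\int_h^1\varepsilon^{-b-1}f(s,\varepsilon,h/\varepsilon)\,d\varepsilon$$
*has a smooth expansion. It consists of pure powers $h^{i-b}$, $i\in\mathbb N_0$, and of terms $h^\gamma\log^lh$ subject to the following.*

1. *If $\gamma+b\notin\mathbb N_0$, then $l\le l_\gamma$. When $l_\gamma=0$, the coefficient of $h^\gamma$ is $\mathrm{f.p.}\int_0^1\varepsilon^{-b-\gamma-1}f_{\gamma0}\,d\varepsilon$.*
2. *If $\gamma+b=i\in\mathbb N_0$, then $l\le l_\gamma+1$. When $l_\gamma=0$, the coefficient of $h^\gamma\log h$ is $-\partial_\varepsilon^if_{\gamma0}(s,0)/i!$.*

*Proof.* Fix a large integer $J$. Split $f$ into the terms with $\gamma\le J$ and a remainder $R$, which is $O(h^J)$ with all parameter derivatives.

Expand each $f_{\gamma l}$ by Taylor's formula in $\varepsilon$, to degree $K=J+b$. A monomial $\varepsilon^i$ contributes
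$$h^{i-b}\int_h^1\eta^{\gamma+b-i-1}\log^l\eta\,d\eta .$$
If $i=\gamma+b$, this equals $-h^\gamma\log^{l+1}h/(l+1)$. Otherwise it is a multiple of $h^{i-b}$ plus $h^\gamma$ times a polynomial of degree $l$ in $\log h$.

The Taylor remainder $\varepsilon^{K+1}g(\varepsilon)$ contributes
$$h^\gamma\int_0^1\varepsilon^{K-b-\gamma}g(\varepsilon)\log^l(h/\varepsilon)\,d\varepsilon+O(h^{J+1}).$$
For $l=0$ these formulas give the stated coefficients.

Finally, write $R(\varepsilon,\eta)=\sum_{i<J}\varepsilon^iR_i(\eta)+O(\varepsilon^J\eta^J)$, where $R_i=O(\eta^J)$. This contributes
$$\sum_{i<J}h^{i-b}\int_0^1\eta^{b-i-1}R_i(\eta)\,d\eta+O\big(h^{J-b}|\log h|\big).$$
Every step may be differentiated in $s$, and $J$ is arbitrary. ∎

## 4. The dilation identity

Fix a singular point $p$ and a chart $(y,r)$ centred at it. In Lesch's setting $r=x$ and $b=0$. In the stratified setting put $\nu=\mu$. Using the maximum norm for $y$, set
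$$O_R=\{|y|<R,\ r<R\},\qquad\Phi_{\varepsilon,w}(y,r)=(w+\varepsilon y,\ \varepsilon r).$$
These maps act as the identity on the link. We are free to multiply the coordinates $(y,r)$ by a large constant, and we assume the chart contains $O_8$.

**Definition.** A *zoom* of $(L_s)$ at $p$ is a regular family $L_{s,\varepsilon,w}$ on $X$, with $(s,\varepsilon,w)\in S\times[0,1]\times[-1,1]^b$, that has the following property. For $\varepsilon>0$, the operator $L_{s,\varepsilon,w}$ on $O_5$ is isomorphic via $\Phi_{\varepsilon,w}$ to $\varepsilon^\nu L_s$.

Fix $\chi\ge0$ in $C_c^\infty(\{|y|<1/8\})$ with $\int\chi=1$. Fix a smooth nonincreasing $\omega(r)$, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. Put $\psi=-r\omega'$.

Let $\varphi_s$ be smooth on $S\times\tilde X$ and supported in $O_{1/4}$. For a smooth function $f(r)$ supported in $[0,2]$, define
$$G_f(s,\varepsilon,t)=\int\operatorname{Tr}\Big(\chi(y)f(r)\,(\varphi_s\circ\Phi_{\varepsilon,w})\,e^{-tL_{s,\varepsilon,w}}\Big)\,dw .$$
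The integrand vanishes for $|w|>3/8$. If $b=0$, omit $\chi$ and the integral. By Lemma 4, $G_f$ is tempered.

**Proposition 8.** *Let $(L_s)$ be a regular family with a zoom at $p$, and put $h=t^{1/\nu}$. There is a tempered function $F\equiv G_\psi$ such that*
$$\operatorname{Tr}(\varphi_se^{-tL_s})\equiv h^{-b}G_\omega(s,h,1)+\int_h^1\varepsilon^{-b-1}F\big(s,\varepsilon,(h/\varepsilon)^\nu\big)\,d\varepsilon .\tag{5}$$

The first term on the right has a Taylor expansion in the powers $h^{i-b}$. The second is governed by $G_\psi$, whose test function lives in $\{1\le r\le2\}$, away from the stratum of $p$.

*Proof.* We suppress $s$. Lemma 5 for the translations $\Phi_{1,w}$, together with (I), gives
$$G_\omega(1,t)\equiv\int\operatorname{Tr}\big(\chi(y-w)\varphi e^{-tL}\big)dw=\operatorname{Tr}(\varphi e^{-tL}).\tag{6}$$

We claim that, with $\kappa\in[1/2,1]$ as a further parameter,
$$G_{\omega(\cdot/\kappa)}(\varepsilon,t)\equiv\kappa^{-b}\,G_\omega(\kappa\varepsilon,\kappa^{-\nu}t).\tag{7}$$

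Insert $1=\kappa^{-b}\int\chi((y-v)/\kappa)\,dv$ into the trace on the left. Only $|v|\le1/4$ contributes.

We have $\Phi_{\varepsilon,w}\circ\Phi_{\kappa,v}=\Phi_{\kappa\varepsilon,w+\varepsilon v}$. So for $\varepsilon>0$, the operator $L_{\kappa\varepsilon,w+\varepsilon v}$ on $O_3$ is isomorphic via $\Phi_{\kappa,v}$ to $\kappa^\nu L_{\varepsilon,w}$. Both operators vary in regular families, and the maps $\Phi_{\kappa,v}$ form a compact family. Lemma 5 therefore applies *uniformly as $\varepsilon\to0$*.

Up to a uniform $O(t^\infty)$, the left side of (7) thus equals
$$\kappa^{-b}\iint\operatorname{Tr}\Big(\chi(v+\kappa y)\chi(y)\omega(r)\,(\varphi\circ\Phi_{\kappa\varepsilon,w+\varepsilon v})\,e^{-\kappa^{-\nu}tL_{\kappa\varepsilon,w+\varepsilon v}}\Big)\,dw\,dv .$$
Substitute $w'=w+\varepsilon v$, and use $\int\chi(v+\kappa y)\,dv=1$. The result is the right side of (7). Both sides are tempered, so (I) proves (7).

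Differentiating (7) at $\kappa=1$ gives
$$G_\psi\equiv(\varepsilon\partial_\varepsilon-\nu t\partial_t-b)\,G_\omega=:F .$$
By the definition of $F$,
$$\frac d{d\varepsilon}\Big[\varepsilon^{-b}G_\omega(\varepsilon,\varepsilon^{-\nu}t)\Big]=\varepsilon^{-b-1}F(\varepsilon,\varepsilon^{-\nu}t).$$
Integrate from $h$ to $1$ and use (6). ∎

## 5. Induction over the strata

**Proposition 9.** *Let $\mathfrak F$ be a class of regular families on a stratified space $X$. Suppose that every member of $\mathfrak F$ has, at every singular point, a zoom that again belongs to $\mathfrak F$. Then the conclusion of Theorem 1 holds for every member, and the expansion is smooth.*

*Proof.* For a stratum $Y$, define $\ell_Y(j)$ like $\ell(j)$, using only singular strata $Y'\ge Y$. For the regular part, $\ell_M=0$. We prove the following claim by descending induction on $\dim Y$.

*Claim.* Let $(L_s)\in\mathfrak F$ and $p\in Y$, and let $\varphi_s$ be supported sufficiently near $p$. Then (3) holds smoothly, with $\ell_Y$ in place of $\ell$. Moreover, for $j<j_0$,
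$$c_{j0}=\int\varphi_s\,a_j(L_s)\qquad\text{and}\qquad\sup_s\int|\varphi_s\,a_j(L_s)|<\infty .$$

A partition of unity then proves the proposition. For regular points the claim is Lemma 6.

Let $Y$ be singular of dimension $b$, and choose a zoom in $\mathfrak F$. The test function in $G_\psi$ is supported in a fixed compact set that meets only strata $Y'>Y$. Apply the induction hypothesis to the zoom, with parameters $(s,\varepsilon,w)$, and use a partition of unity.

It follows that $F(s,\varepsilon,h^\mu)$ has a smooth expansion in the terms
$$h^{j-n}\log^lh,\qquad l\le\max_{Y'>Y}\ell_{Y'}(j).$$
Apply Lemma 7 to (5). New pure powers and an extra logarithm arise only when $j-n+b\ge0$, that is, when $\operatorname{codim}Y\le j$. In that case $Y$ can be added to any of the chains. So the power of the logarithm is at most $\ell_Y(j)$.

Now let $j<j_0$, and suppress $s$. The coefficient of $h^{j-n}$ in $F$ is
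$$F_j(\varepsilon)=\int dw\int_M\chi\,\psi\,(\varphi\circ\Phi_{\varepsilon,w})\,a_j(L_{\varepsilon,w}).$$
On $O_5$ we have $a_j(L_{\varepsilon,w})=\varepsilon^{j-n}\Phi_{\varepsilon,w}^*a_j(L)$. Hence
$$F_j(\varepsilon)=\varepsilon^{j-n+b}\int_M\psi(r/\varepsilon)\,\varphi\,a_j(L).$$
For $r>0$ we have $\int_0^1\psi(r/\varepsilon)\,d\varepsilon/\varepsilon=\omega(r)$, which is $1$ on $\operatorname{supp}\varphi$. Lemma 7 therefore gives
$$c_{j0}=\int_0^1\varepsilon^{n-j-b-1}F_j(\varepsilon)\,d\varepsilon=\int_M\varphi\,a_j(L).$$

To justify the interchange of integrals, repeat the computation with $|\varphi a_j|$. The corresponding $F_j$ is uniformly bounded by the induction hypothesis, and $n-j-b\ge1$. Since $\psi\ge0$, Tonelli's theorem gives the uniform bound on $\int|\varphi a_j|$. ∎

## 6. Proof of Theorem 1

Ellipticity and semiboundedness imply that the edge symbol is positive definite. In particular $\mu=2k$ is even.

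### Sobolev estimates

The metric $\rho^{-2}g$ has bounded geometry. To see this, take a point $(y_0,r_0,z_0)$ of a chart and put $\rho_0=r_0\rho_Z(z_0)$. Use the coordinates $(y-y_0)/\rho_0$ and $(r-r_0)/\rho_0$, together with inductively constructed coordinates on $Z$ centred at $z_0$.

On a coordinate ball of fixed size, the following are then uniformly bounded in $C^\infty$: the metric $\rho^{-2}g$, its inverse, $(\rho/\rho_0)^{\pm1}$, and the coefficients of any given edge operator. So there is a cover by such balls with bounded overlap and a uniform partition of unity [Sh].

Let $|u|_i=\sum_Q\|\rho^{-i}Qu\|$, where $Q$ runs through a finite generating set of $\mathrm{Diff}_e^i$. Summing the Euclidean inequalities over the balls gives, for $u,v\in C_c^\infty(M;E)$,
$$|(Pu,v)|\le C|u|_i|v|_j\quad\text{for }P\in\rho^{-i-j}\mathrm{Diff}_e^{i+j},\tag{8}$$
$$|u|_{k-1}\le C|u|_k^{1-1/k}\|u\|^{1/k},\tag{9}$$
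and Gårding's inequality $(L_0u,u)\ge c|u|_k^2-C\|\rho^{-k}u\|^2$. The constant in (8) is controlled by finitely many edge derivatives of the coefficients.

Adding a large multiple of (H) to Gårding's inequality yields
$$(L_0u,u)\ge c|u|_k^2-C\|u\|^2 .\tag{10}$$

Let $\mathfrak F$ consist of the Friedrichs extensions of all smooth symmetric families in $\rho^{-2k}\mathrm{Diff}_e^{2k}$ that satisfy (10) uniformly. We check the hypotheses of Proposition 9.

### Regularity

By (10), the principal symbols are positive on $M$. By (8) and (10), all form domains equal the completion $V$ of $C_c^\infty$ in $|\cdot|_k$. For large $z_0$, the operators $L_s+z_0:V\to V^*$ form a smooth family of isomorphisms. So the resolvents are smooth.

To verify (W), note that $\|u\|_{L^2(\rho<\delta)}\le C\delta|u|_k$. Only $O(\delta^{-n})$ balls meet $\{\rho\ge\delta\}$, because each has $g$-volume at least $c\delta^n$. Cover each by $O(\delta^{-n})$ coordinate cubes of side $\delta$, and require $u$ to have mean zero on every cube. Under these $O(\delta^{-2n})$ conditions, Poincaré's inequality gives $\|u\|\le C\delta|u|_k$. This proves (R1).

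Cutoffs act boundedly on $V$, and $[L_s,\chi]\in\rho^{1-2k}\mathrm{Diff}_e^{2k-1}$. So (8) and (9) give (R2), with $\theta=1/(2k)$.

### Zooms

In a chart, identify $E$ with a bundle pulled back from $\tilde Z$. After absorbing a smooth positive factor, we may take the $L^2$ measure to be $r^{n-b-1}dy\,dr\,d\mathrm{vol}_Z$. Then $U=\varepsilon^{n/2}\Phi_{\varepsilon,w}^*$ is unitary. Write
$$L_s=(r\rho_Z)^{-2k}\sum_\alpha c_{s,\alpha}W^\alpha,$$
where the $W^\alpha$ are monomials in the generators of §1.3, formed with a connection pulled back from $\tilde Z$.

These generators are invariant under $\Phi_{\varepsilon,w}$. So $L_s^{\varepsilon,w}=\varepsilon^{2k}UL_sU^{-1}$ is obtained by replacing $c_{s,\alpha}$ with $c_{s,\alpha}\circ\Phi_{\varepsilon,w}$. It is symmetric, and smooth down to $\varepsilon=0$.

Choose a smooth $\vartheta(y,r)$ with values in $[0,1]$, supported in $O_6$ and equal to $1$ on $O_5$. Put $\vartheta_\delta=\vartheta(y/\delta,r/\delta)$, and define
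$$L_{s,\varepsilon,w}=L_s+\vartheta_\delta\big(L_s^{\varepsilon,\delta w}-L_s\big)\vartheta_\delta .\tag{11}$$

On $O_{6\delta}$, the differences $c_{s,\alpha}\circ\Phi_{\varepsilon,\delta w}-c_{s,\alpha}$ are $O(\delta)$ with all edge derivatives. The edge derivatives of $\vartheta_\delta$ are bounded uniformly in $\delta$. By (8), the form of the added term is at most $C\delta|u|_k|v|_k$.

For small $\delta$, the family (11) therefore satisfies (10) and lies in $\mathfrak F$. In the coordinates $(y/\delta,r/\delta)$ it is a zoom. Proposition 9 now proves Theorem 1. ∎

## 7. Proof of Theorem 2

Fix the flat bundle and the choice $d=d_{\min}$ or $d=d_{\max}$. Let $\mathfrak F$ consist of the Laplacians $L_s=D_s^2$, with $D_s=d+d_s^*$, for all smooth families of wedge metrics and Hermitian metrics. We work with all degrees at once; every statement restricts to each degree.

The form domain $V_s=\operatorname{dom}d\cap\operatorname{dom}d_s^*$ depends on $s$. But $\operatorname{dom}d$ does not, because the metrics are uniformly equivalent. This is the Hilbert complex viewpoint of [BL].

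Cutoffs preserve $V_s$, and $[D_s,\chi]$ is bounded. So (R2) holds with $\theta=1/2$.

### Smoothness of the resolvent

Give $\operatorname{dom}d$ its graph norm. Let $d^\dagger:L^2\to(\operatorname{dom}d)^*$ be the transpose of $d$ for a fixed inner product. By the Lax–Milgram lemma,
$$J_s=d^\dagger B_sd+B_s:\operatorname{dom}d\to(\operatorname{dom}d)^*$$
is a smooth family of isomorphisms. We have
$$J_s^{-1}B_s=(d_s^*d+1)^{-1},\qquad dJ_s^{-1}d^\dagger B_s=1-(dd_s^*+1)^{-1}.$$
The second identity holds on $\operatorname{dom}d_s^*$, where $d^\dagger B_s=B_sd_s^*$, and hence everywhere by density.

The weak Hodge decomposition now gives
$$(L_s+1)^{-1}=J_s^{-1}B_s-dJ_s^{-1}d^\dagger B_s .$$
This is smooth in operator norm.

### The bound (W)

A bound of this kind is due to [AC]. We prove the uniform version we need by induction on $n$. The case $n=0$ is trivial.

*Step 1: exact cones.* Consider the cone over $Z$, with metric $dr^2+r^2g_Z$, pulled-back bundle data, and the same choice of minimal or maximal extension. Let $P=\deg-\frac12\dim Z$ on forms on $Z$.

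Following [BS2], write forms on the cone as $r^P\alpha+dr\wedge r^P\beta$. This is a unitary identification with pairs $(\alpha,\beta)\in L^2(dr;L^2(Z))^2$. A direct computation shows that $d+d^*$ becomes
$$D_C=\Gamma\Big(\partial_r+\frac Ar\Big),\qquad\Gamma=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad A=\begin{pmatrix}P&-D_Z\\-D_Z&-P\end{pmatrix}.$$
The operator $A$ is self-adjoint on $(\operatorname{dom}D_Z)^2$ and anticommutes with $\Gamma$. By induction it has an orthonormal eigenbasis $e_j$, with eigenvalues $\sigma_j$ satisfying $\sum(1+|\sigma_j|)^{-p}<\infty$ for some $p\ge1$.

If $\phi\in C_c^\infty(0,\infty)$ and $e\in\operatorname{dom}A$, then $\phi e\in\operatorname{dom}D_C$. Indeed, of $d$ and $d^*$, one is a maximal and the other a minimal extension. Membership in the maximal domain is checked in distributions. Membership in the minimal domain follows by approximating $e$ by compactly supported forms.

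Let $u\in\operatorname{dom}D_C$ vanish for $r\ge1$, and put $f=\Gamma^{-1}D_Cu$. Testing against $\phi\,\Gamma e_j$ shows that the components satisfy $u_j'+\sigma_ju_j/r=f_j$. Since $u_j\in L^2$, it follows that
$$u_j(r)=\begin{cases}-\int_r^1(\tau/r)^{\sigma_j}f_j(\tau)\,d\tau,&\sigma_j<1/2,\\[3pt] \ \ \int_0^r(\tau/r)^{\sigma_j}f_j(\tau)\,d\tau,&\sigma_j\ge1/2.\end{cases}$$
On $L^2(0,1)$, these integral operators have squared Hilbert–Schmidt norms $1/(2-4\sigma_j)$ and $1/(2+4\sigma_j)$ respectively. Their direct sum therefore lies in $\mathcal S_{2p}$. So (W) holds on the space of these $u$.

*Step 2: products.* Let $D_0$ be the operator on the product of a flat torus $\mathbb T^b$ and the cone. Projection onto a Fourier mode preserves $C_c^\infty$ and commutes with $d$ and its formal adjoint. So it preserves their minimal and maximal domains.

On the mode $\xi$, the operator $D_0$ is the sum of $\pm D_C$ and an anticommuting bounded self-adjoint operator with square $|\xi|^2$. Hence
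$$\|D_0u\|^2=\sum_\xi\big(|\xi|^2\|u_\xi\|^2+\|D_Cu_\xi\|^2\big).$$
Apply Step 1 to the modes with $|\xi|\le1/\delta$. This gives (W) for the elements of $\operatorname{dom}D_0$ supported in $r\le1$.

Put $R=(1+D_0^2)^{-1}$ and $K=d_0^*R$. Both map $L^2$ boundedly into $\operatorname{dom}D_0$. So $\chi R$ and $\chi K$ lie in a Schatten class for every cutoff $\chi$ supported in $r\le1$. Moreover,
$$u=dKu+Kdu+Ru\qquad\text{for }u\in\operatorname{dom}d.\tag{12}$$

*Step 3: general metrics.* Embed a small chart of $X$ in this product. Let $u\in V_s$ be supported in a fixed compact subset of the chart. Choose $\chi$ supported in the chart and equal to $1$ near that set.

The domain of $d$ is local and does not change under equivalent metrics, so (12) applies to $u$. Pairing with $u$ gives
$$\|u\|_s^2=(\chi Ku,d_s^*u)_s+(\chi Kdu+\chi Ru,\,u)_s .$$
The operators $\chi K$ and $\chi R$ do not depend on $s$. After imposing $O(\delta^{-m})$ linear conditions on $u$, for a suitable $m$, the right side is at most $C\delta^2\|u\|_{V_s}^2$.

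Near regular points, the same bound follows from interior ellipticity and Poincaré's inequality. A partition of unity proves (W). So the members of $\mathfrak F$ are regular.

### Zooms

In a chart, the flat bundle is pulled back from $\tilde Z$. Use the coframe consisting of $dy$, $dr$, and $r$ times a wedge coframe of $Z$. In this coframe, the matrix of $\varepsilon^{-2}\Phi_{\varepsilon,w}^*g_s$ is the matrix of $g_s$ composed with $\Phi_{\varepsilon,w}$. It is smooth and positive definite down to $\varepsilon=0$.

With $\vartheta$ as in §6, define the wedge metrics
$$g_{s,\varepsilon,w}=\vartheta\,\varepsilon^{-2}\Phi_{\varepsilon,w}^*g_s+(1-\vartheta)g_s .$$
Glue the Hermitian metrics in the same way, without the factor $\varepsilon^{-2}$. The resulting family lies in $\mathfrak F$.

On $O_5$, the map $U=\varepsilon^{n/2-\deg}\Phi_{\varepsilon,w}^*$ is unitary and satisfies $dU=\varepsilon Ud$. It preserves the compactly supported parts of the minimal and maximal domains of $d$ and of its formal adjoint. So the family is a zoom, and Proposition 9 proves Theorem 2. ∎

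## 8. Proof of Theorem 3

Again $\mu=2k$. Let $L^\varepsilon$ be the operator (1) with $A_i(\varepsilon x)$ in place of $A_i(x)$. For $\varepsilon>0$, it is the conjugate of $\varepsilon^\nu L_0$ by a unitary dilation. Letting $\varepsilon\to0$ shows that $L^0$ is symmetric and nonnegative on $C_c^\infty((0,\infty)\times N)$.

Put $\eta=\min(\nu,1)/4$. Let $[u]$ be a norm that is the $H^k$ norm away from $N$ and is given near $N$ by
$$[u]=\sum_{i+j\le k}\big\|x^{\eta-\nu/2}(x\partial_x)^i\nabla_N^ju\big\| .$$
Let $P$ be a Fuchs type operator of order $2k$ and weight $\nu$ whose coefficients vanish at $x=0$. Since $1-2\eta\ge1/2$, integration by parts gives
$$|(Pu,v)|\le C\delta^{1/2}[u][v]\qquad\text{for }u,v\text{ supported in }x\le\delta.\tag{13}$$

The next lemma replaces (H).

**Lemma 10.** *For $u\in C_c^\infty(M;E)$ we have $(L_0u,u)\ge c[u]^2-C\|u\|^2$.*

*Proof.* First let $u$ be supported in the collar. Put $x=e^{-\sigma}$ and $u=x^{(\nu-1)/2}v$, so that $v$ is supported in $\sigma>0$. With the unitary Fourier transform in $\sigma$,
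$$(L^0u,u)=\int_{\mathbb R}\big(p(\tau)\hat v,\hat v\big)\,d\tau,\qquad p(\tau)=\sum_mA_m(0)\Big(i\tau+\frac{1-\nu}2\Big)^m .$$
This identity holds on the whole infinite cone, so $p(\tau)\ge0$ for real $\tau$.

Let $\Lambda=(1+\tau^2+\nabla_N^*\nabla_N)^{1/2}$. By parameter ellipticity, $\Lambda^{2k}p^{-1}$ is uniformly bounded for large real $\tau$. By the analytic Fredholm theorem, $p^{-1}$ is meromorphic [Le, §1.1].

Let $\tau_1,\dots,\tau_J$ be its real poles, repeated according to order, and put
$$Q(\tau)=\prod_{j}\frac{\tau-\tau_j}{\tau-i}.$$
Then $|Q|^2\Lambda^{2k}p^{-1}$ is uniformly bounded on $\mathbb R$, so $|Q|^4\Lambda^{4k}\le Cp^2$. The square root is operator monotone, and hence $|Q|^2\Lambda^{2k}\le Cp$.

The function $Q$ is bounded and holomorphic in the lower half plane, and $|Q|\ge c$ on the line $\operatorname{Im}\tau=-\eta$. Let $f=\partial_\sigma^m\nabla_N^jv$ with $m+j\le k$. By the Paley–Wiener theorem, $Q\hat f$ lies in the Hardy space of the lower half plane. Therefore
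$$\|e^{-\eta\sigma}f\|^2=\|\hat f(\cdot-i\eta)\|^2\le C\|(Q\hat f)(\cdot-i\eta)\|^2\le C\|Q\hat f\|^2\le C(L^0u,u).$$
Thus $[u]^2\le C(L^0u,u)$. By (13), applied to $L_0-L^0$, the same holds for $L_0$ when $u$ is supported sufficiently near $N$.

For general $u$, choose cutoffs with $\chi_1^2+\chi_2^2=1$, where $\chi_1$ is supported in that neighbourhood and equals $1$ near $N$. Apply the estimate just proved to $\chi_1u$, and the interior Gårding inequality to $\chi_2u$.

The operator $L_0-\sum\chi_iL_0\chi_i$ has order at most $2k-1$ and is compactly supported in $M$. By interpolation, its form is at most $\delta[u]^2+C_\delta\|u\|^2$ for every $\delta>0$. Since $[u]\le C([\chi_1u]+[\chi_2u])$, the lemma follows. ∎

### The zoom

Let $V$ be the form domain of $L_F$. By Lemma 10, $[u]\le C\|u\|_V$. As in (11), set
$$L_\varepsilon=L_0+\vartheta_\delta(L^\varepsilon-L_0)\vartheta_\delta .$$
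The functions $(A_i(\varepsilon x)-A_i(x))/x$ are smooth in $(\varepsilon,x)$, and $[\vartheta_\delta u]\le C[u]$ uniformly in $\delta$. By (13), the added term is a smooth family of bounded forms on $V$, of norm $O(\delta^{1/2})$.

For small $\delta$, the Friedrichs extensions of all $L_\varepsilon$ therefore have form domain $V$, with uniformly equivalent norms. Their resolvents are smooth in $\varepsilon\in[0,1]$.

Criterion (W) follows as in §6. Indeed, $\|u\|_{L^2(x<a)}\le Ca^{\nu/4}[u]$. The set $\{x\ge a\}$ is covered by $O(|\log a|)$ balls of fixed size in the cylindrical metric.

Property (R2) follows from interior interpolation, because every cutoff is a constant plus an element of $C_c^\infty(M)$. So $(L_\varepsilon)$ is regular. In the coordinate $x/\delta$, which we now call $x$, it is a zoom of $L_1=L_F$.

### The coefficients

By scaling,
$$\int_Na_j(L^\varepsilon)=x^{-\gamma_j-1}\alpha_j(\varepsilon x)\,dx .$$
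The left side is smooth down to $\varepsilon=0$, so $\alpha_j$ is smooth at $0$.

Take $\varphi(x)$ equal to $1$ near $0$ and supported in $x<1/4$. By Lemma 6, the function $F$ of Proposition 8 has the smooth expansion
$$F(\varepsilon,h^\nu)\sim\sum_jF_j(\varepsilon)h^{\gamma_j},\qquad F_j(\varepsilon)=-\int_1^2\omega'(x)\,x^{-\gamma_j}(\varphi\alpha_j)(\varepsilon x)\,dx .$$
Apply Lemma 7 to (5), with $b=0$. The pure powers $h^i$ give the terms $\beta_it^{i/\nu}$. For the remaining terms there are two cases.

- Suppose $\gamma_j\notin\mathbb N_0$. The finite part is then invariant under rescaling the variable, and $-\int\omega'=1$. So the coefficient of $h^{\gamma_j}$ is
$$\mathrm{f.p.}\int_0^1\varepsilon^{-\gamma_j-1}F_j(\varepsilon)\,d\varepsilon=\mathrm{f.p.}\int_M\varphi\,a_j .$$
- Suppose $\gamma_j=i\in\mathbb N_0$. Then $F_j^{(i)}(0)=\alpha_j^{(i)}(0)$. Since $\log h=\nu^{-1}\log t$, this gives the stated logarithmic term. The coefficient of $h^i$ is matched by the choice of $\beta_i$.

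Adding the interior expansion of $\operatorname{Tr}((1-\varphi)e^{-tL_F})$ proves the expansion for $L_F$.

### Other extensions

By [Le, Proposition 1.3.16], the minimal domain of $L_0$ has finite codimension in the maximal one. So the deficiency indices equal some finite number $m$.

By the min–max principle, every self-adjoint extension $L$ is bounded below, and the eigenvalue counting functions satisfy $N_F\le N_L\le N_F+m$. Hence
$$0\le\operatorname{Tr}e^{-tL}-\operatorname{Tr}e^{-tL_F}=t\int(N_L-N_F)(\lambda)\,e^{-t\lambda}d\lambda\le m\,e^{-t\min\operatorname{spec}L}.$$
This proves (4). ∎

## References

[AC] J. A. Álvarez López, M. Calaza, *Witten's perturbation on strata*, Asian J. Math. 21 (2017); arXiv:1205.0348.

[AG] P. Albin, J. Gell-Redman, *The index formula for families of Dirac type operators on pseudomanifolds*, J. Differential Geom. 125 (2023); arXiv:1712.08513.

[ALMP] P. Albin, É. Leichtnam, R. Mazzeo, P. Piazza, *The signature package on Witt spaces*, Ann. Sci. Éc. Norm. Supér. 45 (2012).

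[BL] J. Brüning, M. Lesch, *Hilbert complexes*, J. Funct. Anal. 108 (1992).

[BS1] J. Brüning, R. Seeley, *Regular singular asymptotics*, Adv. Math. 58 (1985).

[BS2] J. Brüning, R. Seeley, *An index theorem for first order regular singular operators*, Amer. J. Math. 110 (1988).

[BS3] J. Brüning, R. Seeley, *The expansion of the resolvent near a singular stratum of conical type*, J. Funct. Anal. 95 (1991).

[Ch] J. Cheeger, *Spectral geometry of singular Riemannian spaces*, J. Differential Geom. 18 (1983).

[Gi] J. B. Gil, *Full asymptotic expansion of the heat trace for non-self-adjoint elliptic cone operators*, Math. Nachr. 250 (2003).

[Gk] P. B. Gilkey, *Invariance Theory, the Heat Equation, and the Atiyah–Singer Index Theorem*, 2nd ed., CRC Press, 1995, Chapter 1.

[GKM1] J. B. Gil, T. Krainer, G. A. Mendoza, *Trace expansions for elliptic cone operators with stationary domains*, Trans. Amer. Math. Soc. 362 (2010); arXiv:0811.3776.

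[GKM2] J. B. Gil, T. Krainer, G. A. Mendoza, *Dynamics on Grassmannians and resolvents of cone operators*, Anal. PDE 4 (2011); arXiv:0907.0023.

[GKM3] J. B. Gil, T. Krainer, G. A. Mendoza, *On the closure of elliptic wedge operators*, J. Geom. Anal. 23 (2013); arXiv:1007.2397.

[HLV] L. Hartmann, M. Lesch, B. Vertman, *Resolvent trace asymptotics on stratified spaces*, Pure Appl. Anal. 3 (2021); arXiv:1810.04204.

[KLP] K. Kirsten, P. Loya, J. Park, *The ubiquitous ζ-function and some of its "usual" and "unusual" meromorphic properties*, J. Phys. A 41 (2008); arXiv:0812.0385.

[Le] M. Lesch, *Operators of Fuchs Type, Conical Singularities, and Asymptotic Methods*, Teubner-Texte zur Mathematik 136, 1997; arXiv, July 1996.

[Lo] P. Loya, *On the resolvent of differential operators on conic manifolds*, Comm. Anal. Geom. 10 (2002).

[MV] R. Mazzeo, B. Vertman, *Analytic torsion on manifolds with edges*, Adv. Math. 231 (2012); arXiv:1103.0448.

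[Sh] M. A. Shubin, *Spectral theory of elliptic operators on non-compact manifolds*, Astérisque 207 (1992), Appendix 1.
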